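\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{problem}[theo]{Problem}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Rational points on convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A closed strictly convex surface in $\R^d$ contains $O(n^{d(d-1)/(d+1)})$ points of $\frac1n\Z^d$. We prove that the number of denominators $n$ for which a given surface comes within a factor $c$ of this bound is at most polynomial in $1/c$. In particular, there is no universal surface in the sense of Vershik in any dimension, which Petrov had shown for $d=2$. The proof combines a stopping time for the Hessian with lattice point estimates for quadrics and shadow boundaries.
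\end{abstract}

\section{Universal Surfaces}

A {\it convex body} in $\R^d$, $d\geq 2$, is a compact convex set $K$ with non-empty interior. We write $\ext K$ for the set of its extreme points, which is the whole boundary if $K$ is strictly convex. A finite set is in {\it convex position} if each of its points is a vertex of its convex hull. We consider
$$
k_n(K)=\#\left(\ext K\cap \tfrac1n\Z^d\right)
\mbox{ \ and \ }
\alpha=\frac{d(d-1)}{d+1}=d-2+\frac2{d+1}.
$$
Lebesgue measure and Euclidean norm are both denoted by $|\cdot|$, and $B^d$ is the unit ball. The constants implied by $\ll$ and $O(\cdot)$ depend only on $d$ unless indicated otherwise.

The study of $k_n(K)$ goes back to Jarn\'\i k \cite{Jar26}, who showed in 1926 that its largest possible order for $K\subset[0,1]^2$ is $n^{2/3}$. Andrews extended the upper bound to all dimensions.

\begin{theo}[Andrews \cite{And63}]
\label{Andrews}
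A $d$-dimensional polytope $P$ whose vertices lie in a translate of a lattice $\Gamma\subset\R^d$ has $\ll(|P|/\det\Gamma)^{(d-1)/(d+1)}$ vertices.
\end{theo}

It follows that $k_n(K)\ll n^\alpha$ for $K\subset[0,1]^d$, and the integer hull of a large ball shows that this order is attained for each $n$ (see B\'ar\'any, Larman \cite{BaL98}). These extremal bodies depend on $n$. Vershik asked whether a single, ``universal'' curve can serve for infinitely many $n$ (see \cite{Pet06}), and the question makes sense in every dimension.

\begin{problem}
\label{Vershik}
Is there a convex body $K\subset\R^d$ with $\limsup_{n\to\infty} k_n(K)/n^\alpha>0$?
\end{problem}

\begin{theo}[Petrov \cite{Pet06}]
A bounded strictly convex plane curve contains $o(n^{2/3})$ points of $\frac1n\Z^2$.
\end{theo}

For strictly convex surfaces in dimension $d\geq 3$, Petrov \cite{Pet07} proved that $\liminf k_n/n^{d-2}<\infty$, which does not restrict the best denominators. Exponents smaller than $\alpha$ are known under differentiability assumptions, see Swinnerton-Dyer \cite{Swi74}, Schmidt \cite{Sch85} and Bombieri, Pila \cite{BoP89}. To our knowledge, Problem~\ref{Vershik} has been open for every $d\geq 3$.

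We answer it by a uniform estimate, which also strengthens Petrov's theorem in the plane.

\begin{theo}
\label{summable}
For any $d\geq 2$, there exist $p,C>0$ such that every convex body $K\subset[0,1]^d$ satisfies
$$
\sum_{n=1}^\infty\left(\frac{k_n(K)}{n^\alpha}\right)^p\leq C.
$$
In particular, $k_n(K)=o(n^\alpha)$ for every convex body $K\subset\R^d$.
\end{theo}
\noindent{\bf Remark.} Unlike Theorem~\ref{Andrews}, this is sensitive to the shape of the lattice. The lattice $\frac1n\Z^{d-1}\times\frac1{n^2}\Z$ has $\gg n^{d-1}$ points on a fixed piece of the paraboloid $y=|x|^2$, and this is the order allowed by Theorem~\ref{Andrews}.\\

We deduce Theorem~\ref{summable} from a statement that allows all translations and all real dilations. A {\it grid of order} $\lambda>0$ is a set of the form $\lambda^{-1}\Z^d+t$ where $t\in\R^d$.

\begin{theo}
\label{grids}
For any $d\geq 2$, there exists $p_0>0$ with the following property. If $K\subset[0,1]^d$ is a convex body and $0<c\leq\frac12$, then altogether there are at most $c^{-p_0}$ grids $\Lambda$ whose order $\lambda$ satisfies
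$$
\lambda\geq c^{-p_0}\mbox{ \ and \ }\#(\ext K\cap\Lambda)\geq c\lambda^\alpha.
$$
\end{theo}

In the other direction, summable sequences do occur, even for $C^2$ surfaces. For planar constructions of this type, see Plagne \cite{Pla99}.

\begin{theo}
\label{examples}
For any $d\geq 2$, there exists $c_0>0$ with the following property. Given $c_1,c_2,\ldots>0$ with $\sum_{j\geq 1}c_j\leq c_0$, there are thresholds $N_j$ such that for any integers $n_j\geq N_j$, some convex body $K\subset[0,1]^d$ with $C^2$ boundary of positive Gauss curvature satisfies $k_{n_j}(K)\geq c_jn_j^\alpha$ for all $j\geq 1$.
\end{theo}
\noindent{\bf Remark.} Thus $o(n^\alpha)$ cannot be replaced by $O(\varepsilon_nn^\alpha)$ for any fixed sequence $\varepsilon_n\to0$. In addition, a polynomial bound is the right form in Theorem~\ref{grids}, and $p\geq 1$ is necessary in Theorem~\ref{summable}. We do not determine the optimal $p$.\\

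The basic tools are collected in Section~\ref{secTools}, and the examples are built in Section~\ref{secExamples}. Sections~\ref{secShadow} and~\ref{secHomothety} deal with subsets of $\Z^d$ in convex position whose size is close to Andrews' bound. Such a set does not lie on a quadric, and only few homotheties can place such sets on a given convex surface. Section~\ref{secLocal} cuts an arbitrary convex surface into pieces where these facts apply, and Theorems~\ref{summable} and~\ref{grids} are proved in Section~\ref{secProof}.

\section{Lattices adapted to a tangent hyperplane}
\label{secTools}

We set $m=d-1$. First we adjust Theorem~\ref{Andrews} to sets that may not span $\R^d$.

\begin{lemma}
\label{convexposition}
Let $X$ be a non-empty set in convex position.
\begin{description}
\item{(i)} If $X$ lies in a convex set $C$ and in a translate of a lattice $\Gamma$ that has $d$ independent vectors of length at most $\varrho$, then
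$$
\#X\ll\left(|C+\varrho B^d|/\det\Gamma\right)^{(d-1)/(d+1)}.
$$
\item{(ii)} If $R\geq 1$ and $X\subset\Z^d\cap RB^d$ lies in a hyperplane, then $\#X\ll R^{\alpha-2/3}$.
\end{description}
\end{lemma}
\begin{proof}
Fix $x\in X$. By adding suitable points $x+b$, where $b$ is one of the given vectors, we obtain a $d$-dimensional iterated pyramid over $\conv X$. It lies in $C+\varrho B^d$, and all points of $X$ are among its vertices. Hence Theorem~\ref{Andrews} yields (i).

For (ii), we project along a coordinate axis not parallel to the hyperplane, and use (i) in dimension $d-1$ (it is trivial in dimension one). The resulting exponent is $(d-1)(d-2)/d\leq\alpha-\frac23$.
\end{proof}

We need two classical facts about a lattice $\Gamma\subset\R^d$ and its dual $\Gamma^*$ (see Cassels \cite{Cas59}, Chapter VIII).
\begin{description}
\item{(L1)} If all non-zero vectors of $\Gamma^*$ have length at least $\omega$, then $\Gamma$ has $d$ independent vectors of length $\ll1/\omega$.
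\item{(L2)} $\Gamma^*$ has a basis $b_1,\ldots,b_d$ with $|b_1|\cdots|b_d|\ll\det\Gamma^*$.
\end{description}

For $L,s>0$ and a slope $g\in\R^m$, we define a linear map of $\R^m\times\R$ and a lattice by
$$
\Phi_{s,g}(\xi,\eta)=\left(s\xi,\ s\langle g,\xi\rangle+s^2\eta\right)
\mbox{ \ and \ }
\Gamma(L,s,g)=\Phi_{s,g}^{-1}(L^{-1}\Z^d).
$$
The determinant of this lattice is $H_s^{-d}$ where $H_s=Ls^{(d+1)/d}$. Its dual consists of the vectors $L(s(a+qg),s^2q)$ for $a\in\Z^m$ and $q\in\Z$. If such a vector is non-zero and shorter than $\theta H_s$, where $\theta s^{1/d}\leq 1$, then
\begin{equation}
\label{shortdual}
|a+qg|<\theta s^{1/d}\mbox{ \ and \ }1\leq |q|<\theta s^{-m/d}.
\end{equation}
Only few slopes have this property.

\begin{lemma}
\label{slopes}
Let $I\subset\R^m$ be a cube of side $\ell$, let $0<\varrho\leq 1$ and $T>0$. The set of $g\in I$ such that $|a+qg|\leq\varrho$ for some $a\in\Z^m$ and some integer $1\leq |q|\leq T$ has measure
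$\ll\varrho^m\sum_{1\leq q\leq T}(\ell+1/q)^m$.
\end{lemma}
\begin{proof}
For given $q$, the set is covered by $O((\ell|q|+1)^m)$ balls of radius $\varrho/|q|$.
\end{proof}

\section{Surfaces with many rational points, and the proof of Theorem~\ref{examples}}
\label{secExamples}

We start with the ball of radius $\frac14$ concentric with $[0,1]^d$. Let $f_0$ be the convex function describing its lower boundary, and let $\Omega\subset\R^m$ be a cube of side $\frac1{8d}$ concentric with the domain of $f_0$. On $\Omega$, the function $f_0$ is smooth with positive definite Hessian, and $\nabla f_0$ is bi-Lipschitz.

Choose $\beta_j\geq 1$ such that $\beta_j\to\infty$ and $\sum\beta_jc_j\leq 2c_0$. Rounding the numbers $\beta_jc_j/(2c_0)$ down to powers of $2^{-m}$ and packing in decreasing order, we find disjoint open cubes $\Omega_j\subset\Omega$ with $|\Omega_j|\gg\beta_jc_j/c_0$.

Let $H$ and $t_0$ be large constants depending only on $d$. We fix $j$, put $t=t_0\beta_j^{1/m}$, and for a large integer $n$, we define $s$ by $ns^{(d+1)/d}=H$. We call $x\in\Omega_j$ {\it good} if its distance from $\partial\Omega_j$ exceeds $2ts$, and the dual of $\Gamma(n,s,\nabla f_0(x))$ has no non-zero vector shorter than $H^{1/2}$. By \eqref{shortdual} with $\theta=H^{-1/2}$ and Lemma~\ref{slopes}, the remaining points have measure $O(H^{-d/2}|\Omega_j|)+o(1)$ as $n\to\infty$. Therefore, there is an $N_j$ such that for $n\geq N_j$, we have $ts\leq1$, and at least half of $\Omega_j$ is good.

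If $x$ is good, then by (L1), every unit ball meets $\Gamma(n,s,\nabla f_0(x))$. Hence there exists $(x',y')\in\frac1n\Z^d$ with $|x'-x|\leq s$ and $|y'-f_0(x')|\ll s^2$. A maximal $4ts$-separated set of good points has
$$
\gg|\Omega_j|(ts)^{-m}\gg c_0^{-1}t_0^{-m}H^{-\alpha}c_jn^\alpha
$$
elements, which is at least $c_jn^\alpha$ if $c_0$ is small. The open balls of radius $ts$ around the corresponding points $x'$ are disjoint and lie in $\Omega_j$. Fix a smooth function $\chi$ supported in the open unit ball with $\chi(0)=1$, and for $n=n_j$, let
$$
f_j(x)=\sum_{x'}\big(y'-f_0(x')\big)\,\chi\left(\frac{x-x'}{ts}\right).
$$
The functions $f_j$, $j\geq1$, have disjoint supports, and their $C^2$ norms are $\ll t_0^{-2}\beta_j^{-2/m}$. Thus $\sum_{j\geq 1}f_j$ converges in $C^2$ to a function of norm $\ll t_0^{-2}$. For large $t_0$, adding it to $f_0$ turns the ball into a convex body in $[0,1]^d$ with $C^2$ boundary of positive curvature. This boundary contains all the selected points $(x',y')$, proving Theorem~\ref{examples}. \hfill$\Box$

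\section{Shadow boundaries and quadrics carry few lattice points}
\label{secShadow}

From now on, we set
$$
\vartheta=\frac1{(d+1)^2}\mbox{ \ and \ }\varepsilon=\frac{\vartheta}5.
$$
A hyperplane passes through a point at infinity if it is parallel to the corresponding direction.

\begin{lemma}
\label{shadow}
Let $R\geq 1$, let $X\subset\Z^d\cap RB^d$ be in convex position, and let $o\notin X$ be a point, possibly at infinity. If each $x\in X$ lies on a supporting hyperplane of $\conv X$ passing through $o$, then $\#X\ll R^{\alpha-\vartheta}$.
\end{lemma}
\begin{proof}
We rescale by $\frac1{2R}$, so that $\diam X\leq 1$. If $o$ is at infinity, let $Y$ be the orthogonal projection of $X$ along the direction $o$. Otherwise, we take $o$ as the origin. After splitting $X$ into $2d$ parts, we may assume that $x_d=\max_i|x_i|$ for all $x\in X$. Let $b=\max_{x\in X}x_d$, and let $Y$ be the image of $X$ under $x\mapsto bx/x_d$. This map moves each point of $X$ by at most $\sqrt d$.

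In both cases, $Y$ is a set of diameter $O(1)$ in a copy of $\R^m$, and each $y\in Y$ admits an outer unit normal $u(y)$ to $\conv Y$ within $\R^m$. Moreover, the points of $X$ that are mapped into a convex set $Z\subset\R^m$ lie in a prism or a truncated cone of height at most one, whose volume is at most the $m$-volume of $Z$.

We cover $Y$ as in Dudley \cite{Dud74}. The points $y+u(y)$ lie on the boundary of $\conv Y+B^m$, and for $0<r\leq 1$, they fall into $O(r^{-(d-2)})$ classes of diameter at most $r$. If $y+u$ and $y'+u'$ are in the same class, then $\langle y-y',u-u'\rangle\geq 0$ gives $|y-y'|\leq r$ and $|u-u'|\leq r$, and in turn
$$
0\leq\langle u,y-y'\rangle\leq\langle u-u',y-y'\rangle\leq r^2.
$$
Hence the part of $X$ belonging to one class lies in a convex set of volume $O(r^d)$. We apply Theorem~\ref{Andrews} if this part spans $\R^d$, and Lemma~\ref{convexposition} (ii) if it does not, and obtain
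$$
\#X\ll r^{-(d-2)}\left((rR)^\alpha+R^{\alpha-2/3}\right)
=r^{2/(d+1)}R^\alpha+r^{-(d-2)}R^{\alpha-2/3}.
$$
The choice $r=R^{-1/(2d)}$ completes the proof.
\end{proof}

For quadrics, we use two known estimates, valid for every $\delta>0$ and $R\geq 1$.
\begin{description}
\item{(Q1)} If $a,b,c$ are non-zero integers, then $ax^2+by^2=c$ has $\ll_\delta(|abc|R)^\delta$ integer solutions with $|x|,|y|\leq R$ (see Vaughan, Wooley \cite{VaW95}, Lemma 3.5).
\item{(Q2)} An irreducible conic contains $\ll_\delta R^{1/2+\delta}$ points of $\Z^2\cap RB^2$ (Bombieri, Pila \cite{BoP89}).
\end{description}

\begin{lemma}
\label{quadric}
Let $R\geq 2$, and let $X\subset\Z^d\cap RB^d$ be in convex position. If a non-zero polynomial $G$ of degree at most two vanishes on $X$, then $\#X\ll R^{\alpha-\vartheta}$.
\end{lemma}
\begin{proof}
By Cramer's rule, we may assume that the coefficients of $G$ are integers of size $R^{O(1)}$.

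First let the quadratic part of $G$ have rank at least two. Its Gram determinant on two vectors $u,v$ is a non-zero polynomial of degree at most two in each coordinate, and hence it is non-zero for some $u,v\in\{0,1,2\}^d$. The set $X$ meets $O(R^{d-2})$ cosets of $\Z u+\Z v$. On each of them, completing squares maps the points of $X$ by an injective affine map to integer solutions of an equation $ax^2+by^2=c$ with $ab\neq0$, where $a,b,c,x,y$ are integers of size $R^{O(1)}$. If $c=0$, then the solutions lie on two lines, and account for at most four points of $X$. Otherwise (Q1) applies. We deduce that $\#X\ll R^{d-2+1/(d+1)}\leq R^{\alpha-\vartheta}$.

If the rank is at most one and $X\neq\emptyset$, then the zero set of $G$ is a hyperplane, two parallel hyperplanes, or an affine image of $\{x_2=x_1^2\}$. For a parabola in the plane, we use (Q2) and $\alpha-\vartheta=\frac59$. In all the other cases, the zero set is the boundary of a closed convex set containing a line, and Lemma~\ref{shadow} applies with $o$ at infinity.
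\end{proof}

\section{Homothetic copies of large sets on a convex surface}
\label{secHomothety}

The following statement will control grids of comparable order. Step~1 of the proof counts facets by their normals, as Andrews \cite{And63} does.

\begin{prop}
\label{homothety}
Let $R$ be large in terms of $d$, and let $K\subset\R^d$ be a convex body. There are at most $R^{(d+3)^2}$ maps $\psi(x)=\mu x+t$ with $\frac12\leq\mu\leq1$ and $|t|\leq R$ that send at least $R^{\alpha-\varepsilon}$ points of $\Z^d\cap RB^d$ into $\ext K$.
\end{prop}
\begin{proof}
Suppose that there are more. We divide the range of $(\mu,t)$ into $O(R^{d^2+4d+2})$ cells of side $R^{-d-2}$. One cell contains distinct maps $\psi_1,\ldots,\psi_k$ with $k\geq R$, and
\begin{equation}
\label{close}
|\psi_i^{-1}\psi_j(x)-x|\leq\tau=R^{-d}\mbox{ \ for $x\in RB^d$ and all $i,j$.}
\end{equation}
The sets $X_i=\Z^d\cap RB^d\cap\psi_i^{-1}(\ext K)$ are in convex position, and they span $\R^d$ by Lemma~\ref{convexposition} (ii). A facet of a $d$-dimensional lattice polytope in $RB^d$ has an integer normal of length $\ll R^{d-1}$. Therefore,
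\begin{equation}
\label{gap}
\mbox{lattice points off its hyperplane are at distance more than $2\tau$ from it.}
\end{equation}

\noindent{\bf Step 1} {\it Two of the sets $X_i$ have $\gg R^{\alpha-4\varepsilon}$ common points.}

Let $Y=\bigcup X_i$ and $P=\conv Y$. By \eqref{close}, each $y\in Y$ is within $\tau$ of a boundary point of $\psi_1^{-1}K$. If $u$ is an outer unit normal at that point, then $\langle u,y'-y\rangle\leq2\tau$ for all $y'\in Y$. Hence \eqref{gap} yields $Y\subset\partial P$.

For a facet $F$ of $P$ with primitive outer normal $a_F\in\Z^d$, let $V_F\gg1$ be its $m$-volume divided by $|a_F|$. The surface area of $P$ is $\sum V_F|a_F|\ll R^{d-1}$. Since $N$ distinct non-zero integer vectors have total length $\gg N^{(d+1)/d}$, we have
\begin{equation}
\label{facets}
\#\{F:V_F\geq V\}\ll R^\alpha V^{-d/(d+1)}\mbox{ \ for $V>0$.}
\end{equation}
A triangulation of $F$ using all its lattice points shows that there are $\ll V_F$ of them. In addition, $\#(X_i\cap F)\ll V_F^{(d-2)/d}$. This follows from Theorem~\ref{Andrews} in dimension $d-1$, after forming pyramids with vertices of $F$ if $X_i\cap F$ does not span the hyperplane of $F$.

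Let $Y'$ be the set of lattice points in the facets with $V_F<R^{2d\varepsilon}$. We sum \eqref{facets} over dyadic ranges of $V_F$, use $\frac{d-2}d-\frac d{d+1}\leq-\frac1d$, and obtain
$$
\#Y'\ll R^{\alpha+2\varepsilon}\mbox{ \ and \ }\#(X_i\setminus Y')\ll R^{\alpha-2\varepsilon}.
$$
Thus each $X_i\cap Y'$ has a subset of size $N=\lceil\frac12R^{\alpha-\varepsilon}\rceil$. As $k\geq R\geq 2\#Y'/N$, the Cauchy--Schwarz inequality shows that two of these subsets share at least $N^2/(2\#Y')\gg R^{\alpha-4\varepsilon}$ points.\\

\noindent{\bf Step 2} {\it Any two of the sets $X_i$ have $\ll R^{\alpha-\vartheta}$ common points.}

Let $X=X_i\cap X_j$ for $i\neq j$. By Lemma~\ref{convexposition} (ii), we may assume that $P'=\conv X$ is $d$-dimensional. The homothety $\psi=\psi_i^{-1}\psi_j$ is not the identity. Let $o$ be its center, which is at infinity if $\psi$ is a translation. Both $X$ and $\psi X$ lie on the boundary of $K'=\psi_i^{-1}K$.

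Let $x\in X\setminus\{o\}$. The points $\psi x$ and $\psi^{-1}x$ lie on the line through $x$ and $o$, on opposite sides of $x$, and within $\tau$ of $x$. If this line met ${\rm int}\,P'$, then by \eqref{gap}, one of the two points would lie in ${\rm int}\,P'$. This would give $\psi x\in{\rm int}\,K'$ or $x\in{\rm int}\,\psi P'\subset{\rm int}\,K'$, and both are impossible. Therefore, the line lies in a supporting hyperplane of $P'$, and Lemma~\ref{shadow} applies to $X\setminus\{o\}$.

Since $4\varepsilon<\vartheta$, the two steps contradict each other for large $R$.
\end{proof}

\section{Cutting a convex surface into regular pieces}
\label{secLocal}

Let $K\subset[0,1]^d$ be a convex body, and let $E$ be the set of its extreme points that have an outer normal $(g,-1)$ with $g\in[-1,1]^m$. The set $\ext K$ is the union of $2d$ sets that take this form after a symmetry of the cube. These symmetries map grids to grids of the same order, so it will be enough to study $E$.

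Let $f(x)=\min\{y:(x,y)\in K\}$, with $f=\infty$ outside the projection of $K$. We use the proximal parametrization of Moreau \cite{Mor65}. Each $z\in\R^m$ has a unique decomposition $z=x(z)+g(z)$ where $g(z)$ is a subgradient of $f$ at $x(z)$. Both $x(\cdot)$ and $g(\cdot)$ are $1$-Lipschitz, and $g$ is the gradient of the convex function $f(x(z))+\frac12|g(z)|^2$. In particular, the derivative $Dg$ is almost everywhere a symmetric matrix with eigenvalues in $[0,1]$.

Let $w(z)=(x(z),f(x(z)))$ and $Q_0=[-1,3)^m$. For each $v\in E$, we fix a parameter $z\in Q_0$ with $w(z)=v$, and we write $E(Q)$ for the set of those $v$ whose parameter lies in $Q$.

For a dyadic subcube $Q$ of $Q_0$ with side $s$ and center $z_Q$, let $A_Q$ be the mean of $Dg$ over $Q$, and let $\Phi_Q=\Phi_{s,g(z_Q)}$. For $z=z_Q+s\zeta\in Q$, the {\it normalized coordinates} are
$$
(\xi(\zeta),\eta(\zeta))=\Phi_Q^{-1}\big(w(z)-w(z_Q)\big)
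\mbox{ \ and \ }
\pi(\zeta)=\frac{g(z)-g(z_Q)}s.
$$
Thus $\xi+\pi=\zeta$, the maps $\xi$ and $\pi$ are $1$-Lipschitz, and $\pi$ is the gradient of $\eta+\frac12|\pi|^2$. If $\Delta$ denotes the increment from $\zeta$ to $\zeta'$, then the subgradient inequalities read as
\begin{equation}
\label{subgradient}
0\leq\Delta\eta-\langle\pi(\zeta),\Delta\xi\rangle\leq\langle\Delta\pi,\Delta\xi\rangle.
\end{equation}
In particular, $|(\xi,\eta)|\ll1$.

Let $H$ be large in terms of $d$, and let $L\geq H$ be a power of two. We set
$$
\gamma=\frac{\varepsilon}{2d^2},\quad
\sigma=\frac{\gamma}{4d^2},\quad
R=H^{1+d\gamma},\quad
r=H^{-\gamma/(8m)},\quad
\kappa=r^{4d}.
$$
To the cube $Q$, we attach the lattice $\Gamma_Q=\Gamma(L,s,g(z_Q))$ of determinant $H_s^{-d}$, and note that $H_s^\alpha=L^\alpha|Q|$. We say that $Q$ is
\begin{description}
\item{\it terminal} if it belongs to the last generation with $H_s\geq H$, and hence $H_s<4H$;
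\item{\it degenerate} if $A_Q$ has an eigenvalue outside $[\kappa,1-\kappa]$;
\item{\it thin} if $\Gamma_Q^*$ has a non-zero vector shorter than $H_s^{1-\gamma}$.
\end{description}
Starting from $Q_0$, we subdivide until we meet a cube that has one of these three properties. The resulting {\it stopping cubes} partition $Q_0$. A stopping cube is {\it regular} if it is neither degenerate nor thin, in which case it is terminal. The partition depends only on $K$, $H$ and $L$.

\begin{lemma}
\label{stopping}
Let $\Lambda$ be a grid whose order lies in $[L,2L)$.
\begin{description}
\item{(i)} Every stopping cube satisfies $\#(E(Q)\cap\Lambda)\ll L^\alpha|Q|$.
\item{(ii)} Every degenerate stopping cube satisfies $\#(E(Q)\cap\Lambda)\ll H^{-\sigma}L^\alpha|Q|$.
\item{(iii)} The thin non-degenerate stopping cubes have total volume $\ll H^{-\sigma}$.
\end{description}
\end{lemma}
\begin{proof}
The cube $Q_0$ is not thin because \eqref{shortdual} has no solution for $s=4$ and $\theta\leq\frac12$. Any other stopping cube $Q$ has a parent $Q^+$ that is not thin, and the norm of $\Phi_Q^{-1}\Phi_{Q^+}$ is $O(1)$. It follows from (L1) that for every stopping cube, $\Gamma_Q$ has $d$ independent vectors of length $\ll H^{\gamma-1}\leq r^2$. In normalized coordinates, $\Lambda$ becomes a translate of $\mu\Gamma_Q$ with $\frac12<\mu\leq1$. Hence Lemma~\ref{convexposition} (i) yields (i).

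Let $Q$ be degenerate. There is a unit vector $e$ such that for $\varphi=\pi$ or for $\varphi=\xi$, the mean of $\langle D\varphi\,e,e\rangle$ is at most $\kappa$. As $D\varphi$ is symmetric with eigenvalues in $[0,1]$, the gradient $D\varphi\,e$ of the function $\langle\varphi,e\rangle$ has mean length at most $\sqrt\kappa=r^{2d}$. By the Poincar\'e inequality, this function is within $O(r^{2d})$ of its mean value in $L^1$. Since it is $1$-Lipschitz, a deviation $t$ at a single point forces an $L^1$ deviation $\gg t^{d}$. Therefore, its oscillation is $O(r^2)$.

We divide the range of $\zeta$ into $O(r^{-(d-2)})$ tubes parallel to $e$ whose cross sections have diameter at most $r$. For two points in the same tube, we have
$$
|\Delta\varphi|^2+\langle\Delta\pi,\Delta\xi\rangle=\langle\Delta\varphi,\Delta\zeta\rangle\ll r^2+r|\Delta\varphi|.
$$
Both terms on the left are non-negative, and hence $|\Delta\varphi|\ll r$ and $\langle\Delta\pi,\Delta\xi\rangle\ll r^2$. So on a tube, $\xi$ stays within $O(r)$ of a segment of length $O(1)$, and by \eqref{subgradient}, $\eta$ stays within $O(r^2)$ of an affine function of $\xi$ with slope $O(1)$. These conditions describe a convex set whose $O(r^2)$-neighborhood has volume $O(r^d)$. Lemma~\ref{convexposition} (i) gives
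$$
\#(E(Q)\cap\Lambda)\ll r^{-(d-2)}(rH_s)^\alpha=r^{2/(d+1)}L^\alpha|Q|\leq H^{-\sigma}L^\alpha|Q|,
$$
proving (ii).

For (iii), let $W_s$ be the union of the cubes in question that have side $s$. Fix a smooth compactly supported probability density $\chi$ that is positive on $[-1,1]^m$, and let $g_s$ be the convolution of $g$ with $s^{-m}\chi(\cdot/s)$. If $Q$ is one of these cubes and $z\in Q$, then $|g_s(z)-g(z_Q)|\ll s$, and $Dg_s(z)\gg A_Q$ in the sense of quadratic forms. Thus $\det Dg_s\gg\kappa^m$ on $W_s$. Being the gradient of a smooth convex function, $g_s$ is injective on the set where $Dg_s$ is positive definite. We deduce that
$$
\kappa^m|W_s|\ll|g_s(W_s)|.
$$
On the other hand, $g(z_Q)$ satisfies \eqref{shortdual} with $\theta=H_s^{-\gamma}$. Since $|q|s<\theta s^{1/d}$, we also have $|a+qg_s(z)|\ll\theta s^{1/d}$. The set $g_s(Q_0)$ lies in a cube of side $O(1)$, and Lemma~\ref{slopes} yields
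$$
|g_s(W_s)|\ll(\theta s^{1/d})^m\,\theta s^{-m/d}=H_s^{-\gamma d}.
$$
The numbers $H_s\geq H$ form a geometric progression. Hence $\sum_s|W_s|\ll\kappa^{-m}H^{-\gamma d}=H^{-\gamma d/2}\leq H^{-\sigma}$.
\end{proof}

Regular pieces can be moved into the setting of Sections~\ref{secShadow} and~\ref{secHomothety}.

\begin{lemma}
\label{unimodular}
For any regular cube $Q$, there exists $U_Q\in{\rm GL}(d,\Z)$ such that $2L\diam U_Q(w(Q))\leq R$.
\end{lemma}
\begin{proof}
As $Q$ is terminal and not thin, (L2) provides a basis of $\Gamma_Q^*$ with $|b_i|\ll H^{d-m(1-\gamma)}=H^{1+m\gamma}$. We have $b_i=L\Phi_Q^Tu_i$ for a basis $u_1,\ldots,u_d$ of $\Z^d$, and we take the $u_i$ as the rows of $U_Q$. For $v,v'\in w(Q)$,
$$
L|\langle u_i,v-v'\rangle|=|\langle b_i,\Phi_Q^{-1}(v-v')\rangle|\ll H^{1+m\gamma}=H^{-\gamma}R.\qedhere
$$
\end{proof}

We call a grid $\Lambda$ with order in $[L,2L)$ {\it rich} if $\#(E\cap\Lambda)\geq H^{-\sigma/2}L^\alpha$. A regular cube $Q$ is {\it full} for $\Lambda$ if $\#(E(Q)\cap\Lambda)\geq R^{\alpha-\varepsilon}$.

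\begin{prop}
\label{full}
If $\Lambda$ is rich, then the cubes that are full for $\Lambda$ have total volume at least $1/H$.
\end{prop}
\begin{proof}
By Lemma~\ref{stopping}, the stopping cubes that are not regular carry $\ll H^{-\sigma}L^\alpha$ points of $E\cap\Lambda$. There are $\ll(L/H)^\alpha$ terminal cubes, and $R^{\alpha-\varepsilon}\leq H^{\alpha-\varepsilon/2}$. Hence the regular cubes that are not full carry $\ll H^{-\varepsilon/2}L^\alpha$ points. For large $H$, at least $\frac12H^{-\sigma/2}L^\alpha$ points are left for the full cubes. By Lemma~\ref{stopping} (i), their total volume is $\gg H^{-\sigma/2}$.
\end{proof}

\section{The proofs of Theorem~\ref{summable} and Theorem~\ref{grids}}
\label{secProof}

We keep the notation of Section~\ref{secLocal}, and bound the number of rich grids first for a given $L$.

\begin{prop}
\label{onerange}
For each $L$, there are at most $H^{O(1)}$ rich grids with order in $[L,2L)$.
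\end{prop}
\begin{proof}
Let $Q$ be regular, and let $K'=LU_Q(K-w(z_Q))$. If $Q$ is full for a grid $\Lambda$ of order $\lambda$, then we pick $v\in E(Q)\cap\Lambda$, and set
$$
\psi(x)=\frac L\lambda\,x+LU_Q(v-w(z_Q)).
$$
By Lemma~\ref{unimodular}, the translation part of $\psi$ has length at most $R$, and the set $\lambda U_Q((E(Q)\cap\Lambda)-v)$ lies in $\Z^d\cap RB^d$. This set is mapped by $\psi$ into $\ext K'$. Moreover, $\psi(\Z^d)=LU_Q(\Lambda-w(z_Q))$, so $\psi$ determines $\Lambda$. According to Proposition~\ref{homothety}, $Q$ is full for at most $R^{(d+3)^2}$ grids. By Proposition~\ref{full}, there are at most $|Q_0|HR^{(d+3)^2}$ rich grids.
\end{proof}

It remains to bound the number of relevant values of $L$. Let $h=2^{-\ell}$ be the largest power of two not exceeding $H^{-(d+2)^2}$. Matrices are measured in the Hilbert--Schmidt norm. The next proof uses an interpolation determinant in the manner of Bombieri, Pila \cite{BoP89}.

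\begin{lemma}
\label{oscillation}
If a regular cube $Q$ of side $s$ is full for some grid, then it has a dyadic subcube $Q'$ of side $hs$ with $|A_{Q'}-A_Q|>h$.
\end{lemma}
\begin{proof}
Suppose that there is no such $Q'$, and write $A=A_Q$. Let $\varphi$ be a coordinate of $\pi(\zeta)-A\zeta$. The mean of $\partial_i\varphi$ over any dyadic subcube of side $h$ is at most $h$ in absolute value. Summing along a row of subcubes in the $i$th direction, we see that the means of $\varphi$ over any two of their faces orthogonal to this direction differ by at most $h$. As $\varphi$ is $2$-Lipschitz, it changes by $O(h)$ along any segment parallel to an axis. Hence $\pi=A\zeta+O(h)$.

Since $\xi=\zeta-\pi$, and $\pi$ is the gradient of $\eta+\frac12|\pi|^2$, it follows that
$$
\xi=(I-A)\zeta+O(h)\mbox{ \ and \ }\eta=\tfrac12\langle A\zeta,(I-A)\zeta\rangle+O(h).
$$
The cube $Q$ is not degenerate, so $S=A(I-A)^{-1}$ has norm $\ll1/\kappa\leq H$. We conclude that
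\begin{equation}
\label{nearquadric}
\left|\eta-\tfrac12\langle S\xi,\xi\rangle\right|\ll hH.
\end{equation}

Let $Q$ be full for $\Lambda$. For $\binom{d+2}2$ points of $E(Q)\cap\Lambda$, consider the determinant whose rows list the monomials of degree at most two in their coordinates $(\xi,\eta)$. All entries are $O(1)$, and \eqref{nearquadric} shows after a column operation that the determinant is $O(hH)$.

In normalized coordinates, $\Lambda$ is the image of $\Z^d$ under an affine map of determinant $J\gg H^{-d}$. This map acts on the polynomials of degree at most two with determinant $J^{d+2}$. Therefore, our determinant is an integer multiple of $J^{d+2}\gg H^{-d(d+2)}$, and by the choice of $h$, it vanishes for large $H$.

It follows that a non-zero polynomial of degree at most two vanishes on all of $E(Q)\cap\Lambda$. Lemmas~\ref{unimodular} and~\ref{quadric} yield $\#(E(Q)\cap\Lambda)\ll R^{\alpha-\vartheta}$. As $\varepsilon<\vartheta$, this contradicts that $Q$ is full.
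\end{proof}

A bounded martingale can oscillate only at a bounded number of scales. This is the usual principle of quantitative differentiation (compare Dorronsoro \cite{Dor85}).

\begin{prop}
\label{ranges}
There are at most $H^{O(1)}$ powers of two $L\geq H$ for which a rich grid with order in $[L,2L)$ exists.
\end{prop}
\begin{proof}
Let $M_k$ be the function on $Q_0$ that equals $A_Q$ on each dyadic cube $Q$ of generation $k$. It does not depend on $L$. The $M_k$ form a bounded martingale, so their increments are orthogonal in $L^2(Q_0)$, and
$$
\sum_{k\geq0}\int_{Q_0}|M_{k+\ell}-M_k|^2\leq\ell\int_{Q_0}|Dg|^2\ll\ell.
$$
If $L$ admits a rich grid, and $k$ is the terminal generation for $L$, then the $k$th term is at least $h^{m+2}/H$ by Proposition~\ref{full} and Lemma~\ref{oscillation}. Since terminal cubes satisfy $H\leq Ls^{(d+1)/d}<4H$, a generation is terminal for at most two values of $L$. Hence there are $\ll\ell Hh^{-m-2}=H^{O(1)}$ such $L$.
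\end{proof}

\begin{proof}[Proof of Theorem~\ref{grids}]
Let $H=c^{-p_1}$, where $p_1$ depends only on $d$, and is so large that all the statements above apply and $H^{-\sigma/2}\leq c/(2d)$. A grid of order $\lambda\geq2H$ that contains at least $c\lambda^\alpha$ extreme points of $K$ is rich for one of the $2d$ sets $E$. By Propositions~\ref{onerange} and~\ref{ranges}, there are at most $H^{O(1)}$ such grids.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{summable}]
By Lemma~\ref{convexposition} (i), we have $k_n(K)/n^\alpha\ll1$. By Theorem~\ref{grids}, for each $i\geq 1$, this ratio is at least $2^{-i}$ for at most $2^{ip_0+1}$ values of $n$. Summing over $i$ proves the estimate with $p=p_0+1$. Finally, for an arbitrary convex body $K$, there are $t\in\Z^d$ and a positive integer $N$ such that $K'=(K+t)/N\subset[0,1]^d$. Then $k_n(K)=k_{Nn}(K')=o(n^\alpha)$.
\end{proof}

\end{document}
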